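\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cF}{\mathcal F}
\newcommand{\NP}{\mathrm{NP}}

\title{The Approximability of the Euclidean Group Traveling Salesman and Group Steiner Tree Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Euclidean group Traveling Salesman Problem we are given finite sets of points in the plane and look for a shortest tour that meets every set.
We will prove that for instances of size $n$ the best approximation ratio attainable in quasi-polynomial time is $\Theta(\log^2 n/\log\log n)$, unless NP has deterministic subexponential time algorithms.
Moreover, no polynomial time algorithm has ratio $O(\log n)$ unless $\mathrm P=\NP$.
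This improves the result of Safra and Schwartz~\cite{SS}, who excluded constant ratios, and settles the conjecture that the ratio $O(\sqrt{\log n})$ is NP-hard to achieve.
The same bounds hold for the group Steiner tree problem in the plane and in grid graphs.
In particular, the tight lower bound for group Steiner trees and directed Steiner trees in general graphs no longer depends on the Projection Games Conjecture.
\end{abstract}

\section{Introduction}

The group Traveling Salesman Problem (group TSP) and the group Steiner tree problem are two basic problems in network design.
Given $k$ sets of points, called \emph{groups}, one has to find a shortest tour, respectively a shortest tree, that contains a point of every group.
In the \emph{Euclidean} versions the points lie in $\mathbb R^2$.
The planar setting is the one in which group Steiner trees were introduced, as a model for wiring in chip design~\cite{RW}.
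The Euclidean group TSP is also known as the TSP with (disconnected) neighborhoods~\cite{AH}.
We denote by $n$ the number of points plus the number of groups.

In arbitrary metric spaces both problems can be approximated within $O(\log^2 k/\log\log k)$ in quasi-polynomial time~\cite{GLL,GN}, and Halperin and Krauthgamer~\cite{HK} showed that the ratio $\log^{2-\varepsilon}k$ is hard to achieve.
Their instances contain large sets of equidistant points, so they do not embed into the plane with small distortion.
For the ordinary TSP and the ordinary Steiner tree problem the Euclidean case is much easier than the general one, and it is natural to ask whether the same is true for groups.

The known lower bounds left much room for this.
Safra and Schwartz~\cite{SS} proved that in the plane every constant ratio is NP-hard.
From an unproven hypothesis on vertex covers in hypergraphs they derived a lower bound of order $\log^{(d-1)/d}n$ in $\mathbb R^d$.
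That the ratios $O(\log^{1/2}n)$ in the plane and $O(\log^{2/3}n)$ in $\mathbb R^3$ are intractable remained a conjecture, see~\cite{DT}.

Our main result is that the geometry of the plane does not help at all.
Let $\mathrm{QP}=\bigcup_{a}\mathrm{DTIME}(2^{(\log m)^a})$ and $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{m^\delta})$.
The algorithms in our statements are deterministic, and logarithms are natural.

\begin{theorem}\label{thm:combined}
Assume $\NP\not\subseteq\mathrm{SUBEXP}$.
Then for the Euclidean group TSP and the Euclidean group Steiner tree problem the best approximation ratio attainable in quasi-polynomial time is $\Theta(\log^2 n/\log\log n)$.
That is, the ratio $O(\log^2 n/\log\log n)$ is attainable and no ratio $o(\log^2 n/\log\log n)$ is.
\end{theorem}

The upper bound is the known one for general metrics (see Proposition~\ref{prop:upper}).
Our contribution is the lower bound, which is the last of the following three statements:

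\begin{theorem}\label{thm:hardness}
The following holds for the Euclidean group TSP and for the Euclidean group Steiner tree problem.
\begin{enumerate}
\item[(a)] No polynomial time algorithm has ratio $O(\log n)$, unless $\mathrm P=\NP$.
\item[(b)] For $0<\varepsilon<1$, no quasi-polynomial time algorithm has ratio $O(\log^{2-\varepsilon}n)$, unless $\NP\subseteq\mathrm{QP}$.
\item[(c)] No quasi-polynomial time algorithm has ratio $o(\log^2 n/\log\log n)$, unless $\NP\subseteq\mathrm{SUBEXP}$.
\end{enumerate}
\end{theorem}

As $k\le n$, these statements remain true with $k$ in place of $n$.
All three come from a single reduction with a free parameter $q$.
By a \emph{formula} we always mean an instance of 3-SAT.

\begin{theorem}\label{thm:reduction}
There are constants $\alpha>0$, $b\ge1$ and $m_0$ with the following property.
Given a formula $\varphi$ with $m\ge m_0$ clauses and an integer $q$ with $1\le q\le m$, one can compute in time $m^{bq}$ a positive integer $L$ and a Euclidean group TSP instance $I_q$ with $m\le n\le m^{bq}$ such that:
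\begin{itemize}
\item if $\varphi$ is satisfiable, then $I_q$ has a feasible tour of length at most $L$;
\item otherwise every feasible tour for $I_q$ has length at least $\alpha\, q^2\log m\cdot L$.
\end{itemize}
\end{theorem}

The starting point of our proof is the analysis of the $k$-Opt heuristic by Brodowsky, Hougardy, and Zhong~\cite{BHZ}.
Their bound $\Theta(\log n/\log\log n)$ arises from $q$ length scales in which consecutive scales differ by a factor polynomial in $q$.
In their upper bound, which they derive from local inequalities in a weighted arborescence, every scale contributes at most a constant times the length of an optimal tour.
In their lower bound, which adapts a construction of Chandra, Karloff, and Tovey~\cite{CKT} (see also Alon and Azar~\cite{AA}), all $q$ scales are served by a single short tree, because the vertical segments needed at one scale cost only an $O(1/q)$ fraction of the width of the instance.
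We use these cheap vertical segments to let a tour make \emph{choices}.
At each of the $q$ scales it selects a truth assignment, and its length grows only by a constant factor in total.
In the other direction, the only geometric fact that we need is that each single scale has weight at most a constant times the length of the tour.

The idea of letting groups descend through a recursive tree, so that a quadratic loss occurs at every level, is due to Halperin, Kortsarz, Krauthgamer, Srinivasan, and Wang~\cite{HKKSW} and to Halperin and Krauthgamer~\cite{HK}.
Besides being planar, our reduction differs from~\cite{HK} in two respects.
Its recursive part needs only the constant gap of the basic PCP theorem, which is the reason why the bound in Theorem~\ref{thm:hardness}(c) is tight.
And it is deterministic.

\subparagraph*{Related Results.}
In general metrics the rounding algorithm of Garg, Konjevod, and Ravi~\cite{GKR} together with the tree embeddings of~\cite{FRT} achieves the ratio $O(\log^2 n\log k)$ in polynomial time.
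We do not address the gap between this bound and the quasi-polynomial one.
The lower bound $\log^{2-\varepsilon}k$ of~\cite{HK} holds for trees and assumes that NP has no quasi-polynomial time Las Vegas algorithms.
Grandoni, Laekhanukit, and Li~\cite{GLL} sharpened it to $\Omega(\log^2k/\log\log k)$, assuming the Projection Games Conjecture and that NP has no randomized subexponential time algorithms.

If the neighborhoods are connected regions in the plane, Mata and Mitchell~\cite{MM} achieve the ratio $O(\log k)$ in polynomial time.
This case is APX-hard~\cite{BGK} and NP-hard to approximate within $2-\varepsilon$~\cite{SS}.
For disks a constant ratio is possible~\cite{DT}.
For lines in $\mathbb R^d$, Antoniadis, Kisfaludi-Bak, Laekhanukit, and Vaz~\cite{AKLV} obtain the ratio $O(\log^2 n)$ in time $n^{O(\log\log n)}$ by way of group Steiner trees.

\subparagraph*{Organization of the paper.}
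In Section~\ref{sec:notation} we fix the notation, state the results that we take from the literature, and turn a formula into a system of sets.
In Section~\ref{sec:cells} we use this system to define an arborescence of nested squares together with its groups.
In Section~\ref{sec:lemmas} we show that for an unsatisfiable formula a short tour meets only an $O(1/q)$ fraction of these groups.
In Section~\ref{sec:proof} we gain a second logarithmic factor from the set cover problem and prove Theorems~\ref{thm:reduction} and~\ref{thm:hardness}.
Section~\ref{sec:higher} treats higher dimensions and connected neighborhoods in $\mathbb R^3$.
Section~\ref{sec:norms} treats other norms and graphs and contains the most general form of our result.

\section{Euclidean Group TSP and Set Systems}\label{sec:notation}

For a positive integer $N$ we write $[N]:=\{0,\dots,N-1\}$.
The \emph{density} of a subset $B$ of a finite set $G$ is $|B|/|G|$.

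An instance consists of a finite set $V\subset\mathbb Z^2$ and a list of $k$ non-empty subsets of $V$.
Its \emph{size} is $n:=|V|+k$.
A \emph{tour} $T$ is a closed polygonal curve, which may overlap itself, and $c(T)$ is its length.
A tour is \emph{feasible} if it contains a point of every group.
In the group Steiner tree problem one asks instead for a shortest connected union of finitely many segments that contains a point of every group.
A tour is such a union, and traversing such a union twice gives a tour.
Approximation ratios for the two problems therefore agree up to a factor of~2, and it is enough to consider tours.

\begin{proposition}\label{prop:upper}
The Euclidean group TSP has a quasi-polynomial time approximation algorithm with ratio $O(\log^2k/\log\log k)$.
\end{proposition}

\begin{proof}
Ghuge and Nagarajan~\cite{GN} give a deterministic quasi-polynomial time algorithm with this ratio for the directed Steiner tree problem with $k$ terminals.
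Take the complete digraph on $V$ with distances measured in the 1-norm.
For each group add a terminal, with arcs of length~0 from the points of the group.
Run the algorithm with every point of $V$ as the root, and traverse the best tree twice.
An optimal tour can be shortcut so that its corners lie in $V$, so only a constant factor is lost.
\end{proof}

Our lower bound on the length of a tour rests on the following standard observation.

\begin{lemma}\label{lem:grid}
Let $T$ be a tour and $w>0$.
Then $T$ meets at most $4(c(T)/w+1)$ of the squares $p+[0,w)^2$ with $p\in w\mathbb Z^2$.
\end{lemma}

\begin{proof}
Cut $T$ into $\lfloor c(T)/w\rfloor+1$ arcs of length less than $w$.
Each arc meets at most two rows and at most two columns of squares.
\end{proof}

\subsection{Results from the Literature}

Our reduction uses four known results.
The first is a form of the PCP theorem.

\begin{theorem}[Feige~\cite{Fei}]\label{thm:pcp}
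There are a constant $\varepsilon_0\in(0,1)$ and a polynomial time algorithm that turns a formula $\varphi$ into a formula $\varphi'$ in which every clause has three distinct variables and every variable occurs in exactly five clauses.
If $\varphi$ is satisfiable then so is $\varphi'$.
Otherwise every assignment violates at least an $\varepsilon_0$ fraction of the clauses of $\varphi'$.
\end{theorem}

The second is the logarithmic hardness of set cover.

\begin{theorem}[Raz and Safra~\cite{RS}; see also \cite{DS,Mos}]\label{thm:setcover}
There are a constant $\beta\in(0,1)$ and a polynomial time algorithm that turns a formula with $m$ clauses into a positive integer $\kappa$ and sets $S_0,\dots,S_{s-1}$ whose union $U$ has at least $m$ elements.
If the formula is satisfiable then $U$ can be covered by at most $\kappa$ of the sets.
Otherwise at least $\beta\kappa\log|U|$ sets are needed.
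\end{theorem}

The other two make the reduction deterministic.

\begin{theorem}[Linial, Luby, Saks, and Zuckerman~\cite{LLSZ}]\label{thm:hitting}
Given a finite set $G$, a positive integer $s$ and $\delta\in(0,1)$, one can compute in time polynomial in $|G|s/\delta$ a set $H\subseteq G^s$ that meets every product set $B_0\times\dots\times B_{s-1}\subseteq G^s$ of density at least $\delta$.
\end{theorem}

\begin{theorem}[explicit expanders, see e.g.\ {\cite[Section~2]{Din}}]\label{thm:expander}
There are constants $d_0$ and $\lambda_0<1$ such that for every $N\ge1$ one can compute in time polynomial in $N$ a $d_0$-regular multigraph on $N$ vertices whose random walk matrix has norm at most $\lambda_0$ on the vectors with coordinate sum~0.
\end{theorem}

We will apply expanders in the following form.

\begin{lemma}\label{lem:mixing}
For every $q\ge1$ there is an integer $\Delta\le(2q)^{O(1)}$ such that on every non-empty finite set $G$ one can compute, in time polynomial in $q|G|$, a $\Delta$-regular multigraph with the following property.
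Let $g$ be uniform in $G$, and let $g_1,g_2$ be independently chosen random neighbors of $g$.
Then $g_1$ and $g_2$ are uniform in $G$, and for all $B_1,B_2\subseteq G$ with densities $y_1,y_2$ we have
\[
\Pr[g_1\in B_1\text{ and }g_2\in B_2]~\ge~y_1y_2-\frac{y_1+y_2}{2q}.
\]
\end{lemma}

\begin{proof}
Take the $r$-th power of the graph from Theorem~\ref{thm:expander}, where $r\ge1$ is minimal with $\lambda_0^r\le1/q$, and let $M$ be its random walk matrix.
Regularity implies that $g_1$ and $g_2$ are uniform.
With the inner product of the uniform distribution on $G$, the probability in question is
\[
\langle M\mathbf 1_{B_1},M\mathbf 1_{B_2}\rangle
~=~y_1y_2+\langle M(\mathbf 1_{B_1}-y_1),M(\mathbf 1_{B_2}-y_2)\rangle
~\ge~y_1y_2-\frac{\sqrt{y_1y_2}}{q^2}.
\]
The claim follows from $\sqrt{y_1y_2}\le(y_1+y_2)/2$.
\end{proof}

\subsection{From Formulas to Set Systems}

We put $\eta:=\varepsilon_0/8$.
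The next lemma is the usual encoding of consistent assignments by disjoint sets, padded so that all sets have the same size.

\begin{lemma}\label{lem:system}
From a formula $\varphi$ one can compute in polynomial time an integer $D\ge8$, a set $\Omega$ with $|\Omega|=6D$, and a family $\cF$ of 6-element subsets of $\Omega$ that is partitioned into classes $\cF_0,\dots,\cF_{D-1}$, such that:
\begin{enumerate}
\item[(i)] every class has at most seven members, and every element of $\Omega$ lies in at least one and at most seven members of $\cF$;
\item[(ii)] if $\varphi$ is satisfiable, then $\Omega$ can be covered by taking one set from each class;
\item[(iii)] if $\varphi$ is unsatisfiable, then any collection of pairwise disjoint members of $\cF$ has size at most $(1-\eta)D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi'$ be the formula from Theorem~\ref{thm:pcp}.
It has $3N$ variables and $5N$ clauses for some $N\ge1$.
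We form one class for each variable and one for each clause, so $D=8N$.
For every occurrence of a variable $x$ in a clause $C$, the set $\Omega$ contains two elements $(x,C,0)$ and $(x,C,1)$.
It also contains one private element for each variable and three private elements for each clause.
Thus $|\Omega|=30N+3N+15N=6D$.

The class of a variable $x$ has a set $F_{x,z}$ for each $z\in\{0,1\}$.
It consists of the private element of $x$ and the five elements $(x,C,z)$.
The class of a clause $C$ has a set $F_{C,\sigma}$ for each of the seven assignments $\sigma$ to its variables that satisfy $C$.
It consists of the private elements of $C$ and the three elements $(x,C,1-\sigma(x))$.
A private element lies in two or in seven sets, and any other element lies in at least one and at most five sets.
This gives~(i).
The sets that agree with a satisfying assignment of $\varphi'$ cover $\Omega$, which gives~(ii).

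For (iii) take a collection of pairwise disjoint sets.
Because of the private elements it has at most one set from each class.
Let $r$ be the number of classes that it does not use.
Give $x$ the value $z$ if $F_{x,z}$ is in the collection, and set the remaining variables arbitrarily.
If $x$ occurs in $C$ and $F_{x,z}\cap F_{C,\sigma}=\emptyset$, then $\sigma(x)=z$.
Hence a clause is satisfied whenever its class and the classes of its three variables are used.
So at most $5r$ clauses are violated, and we get $5r\ge\varepsilon_0\cdot5N$, that is, $r\ge\eta D$.
\end{proof}

We need a version of (iii) for weighted sets.
For numbers $y_F\ge0$, $F\in\cF$, we define
\begin{equation}\label{eq:moments}
\mu:=\frac1D\sum_{F\in\cF}y_F,\qquad
Q:=\frac1D\sum_{F\in\cF}y_F^2,\qquad
P:=\frac1{6D}\sum_{\{F,F'\}}|F\cap F'|\,y_Fy_{F'},
\end{equation}
where the last sum runs over the unordered pairs of distinct members of $\cF$.

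\begin{lemma}\label{lem:quadratic}
If $\varphi$ is unsatisfiable, then for all non-negative numbers $y_F$ we have
\[
\mu^2~\le~\Bigl(1-\frac\eta2\Bigr)Q+\frac{168}{\eta}\,P.
\]
\end{lemma}

\begin{proof}
Call $F$ \emph{dominant} if $y_F>y_{F'}$ for every other set $F'\in\cF$ that meets $F$.
The dominant sets are pairwise disjoint, so there are at most $(1-\eta)D$ of them.
By the Cauchy--Schwarz inequality they contribute at most $\sqrt{(1-\eta)Q}$ to $\mu$.

For every non-dominant set $F$ choose a set $F'\ne F$ that meets $F$ and has $y_{F'}\ge y_F$.
Then $y_F^2\le y_Fy_{F'}$, and each unordered pair is chosen at most twice.
Hence the sum of $y_F^2$ over the non-dominant sets is at most $12DP$.
There are at most $7D$ such sets, so they contribute at most $\sqrt{84P}$ to $\mu$.
One more application of the Cauchy--Schwarz inequality yields
\[
\mu^2~\le~\Bigl(\sqrt{1-\eta}\,\sqrt Q+\sqrt{\eta/2}\,\sqrt{168P/\eta}\Bigr)^2
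~\le~\Bigl(1-\frac\eta2\Bigr)\Bigl(Q+\frac{168}\eta P\Bigr).\qedhere
\]
\end{proof}

\section{Arborescences and Nested Cells}\label{sec:cells}

In this section we place the set system of Lemma~\ref{lem:system} in the plane, at $q$ scales simultaneously.
We first explain the idea informally.

Along the bottom of a square we put $D$ blocks side by side, one for each class.
A block has one row for each set in its class, and a row consists of $q$ small squares (see Figure~\ref{fig:cell}).
A curve that crosses the square from left to right can choose one row in each block.
The rows are $q$ times as long as they are high, so the vertical moves add only an $O(1/q)$ fraction to the length.
We can therefore repeat the construction inside the small squares, to a depth of $q$.

A group picks an element $\omega\in\Omega$ and continues in one small square of every row whose set contains $\omega$.
If the formula is satisfiable, the chosen rows can cover $\Omega$, and then the curve meets every group.
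If it is not, the curve has to use overlapping sets or leave out many blocks, and this causes a loss at every scale.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.7]
\foreach \i/\r in {0/2,1/4,2/2,3/4,4/4} {
  \fill[black!10] (3*\i,0) rectangle (3*\i+3,\r);
  \draw[gray] (3*\i,0) grid (3*\i+3,\r);
  \node at (3*\i+1.5,-0.6) {$\cF_{\i}$};
}
\draw[dashed] (0,0) -- (0,5);
\draw[dashed] (15,0) -- (15,5);
\draw[red,line width=1.6] (0,0) -- (0,1) -- (3,1) -- (3,0) -- (3,3) -- (6,3) -- (6,0)
  -- (9,0) -- (9,2) -- (12,2) -- (12,0) -- (12,1) -- (15,1) -- (15,0);
\fill (0,0) circle (1.2mm) node[left] {$p$};
\fill (15,0) circle (1.2mm) node[right] {$p+(W^h,0)$};
\end{tikzpicture}
\caption{A schematic picture of the bottom of an $h$-cell and its children (gray) for $q=3$, with fewer classes and rows than in the actual construction. The red path chooses one row for each class. In Lemma~\ref{lem:path} the bottom side of each chosen child is replaced recursively by a path of the same kind.}
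\label{fig:cell}
\end{figure}

\bigskip
For the formal construction fix a formula $\varphi$, the set system of Lemma~\ref{lem:system}, and an integer $q\ge1$.
Put $W:=qD$.
For $0\le h\le q$ an \emph{$h$-cell} is a square $p+[0,W^h)^2$ with $p\in W^h\mathbb Z^2$, and $p$ is its \emph{corner}.

Number the members of each class starting from~0.
Let $v$ be an $h$-cell with corner $p$, where $h\ge1$.
If $F$ is member number $a$ of $\cF_i$ and $t\in[q]$, then the \emph{child} $v(F,t)$ is the $(h-1)$-cell with corner
\[
p+W^{h-1}\cdot(iq+t,\;a).
\]
Since $iq+t<W$ and $a\le6<W$, the children of $v$ are pairwise disjoint subsets of $v$.
There are at most $7W$ of them.
The descendants of $v$, including $v$ itself, form an arborescence $A_v$ whose leaves are 0-cells.

Next we define the groups.
With $\Delta$ as in Lemma~\ref{lem:mixing}, let
\[
G_0:=\{*\},\qquad G_h:=\Omega\times[q]\times G_{h-1}\times[\Delta]^7\quad(1\le h\le q).
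\]
On each $G_h$ we fix the graph from Lemma~\ref{lem:mixing} and a numbering of the edges at every vertex.
For every $h$-cell $v$ and every $g\in G_h$ we define a point set $R(v,g)$.
If $h=0$, it consists of the corner of $v$.
If $h\ge1$, write $g=(\omega,t,g',j_1,\dots,j_7)$.
Let $F_1,\dots,F_f$ be the members of $\cF$ that contain $\omega$, in a fixed order, so $1\le f\le7$.
Let $g_i\in G_{h-1}$ be the neighbor of $g'$ along its edge number $j_i$.
Then
\begin{equation}\label{eq:groups}
R(v,g)~:=~\bigcup_{i=1}^f R\bigl(v(F_i,t),g_i\bigr).
\end{equation}
By induction $R(v,g)$ is a non-empty set of corners of leaves of $A_v$.
In particular $R(v,g)\subseteq v$.

Independent choices of $g_1,\dots,g_f$ would make $|G_q|$ doubly exponential in $q$.
Reusing $g'$ by means of an expander, as in the generator of Impagliazzo, Nisan, and Wigderson~\cite{INW}, gives
\begin{equation}\label{eq:size}
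|G_q|~=~(6W\Delta^7)^q .
\end{equation}

In the satisfiable case one short path meets all of these sets.

\begin{lemma}\label{lem:path}
Let $\varphi$ be satisfiable and let $v$ be an $h$-cell with corner $p$.
Then there is a walk in the integer grid from $p$ to $p+(W^h,0)$ that has length at most $(1+12h/q)\,W^h$ and meets $R(v,g)$ for every $g\in G_h$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:system}(ii) we can choose sets $F^{(i)}\in\cF_i$, $i\in[D]$, that cover $\Omega$.
We use induction on $h$.
For $h=0$ take the unit segment.

For $h\ge1$ do the following for $i=0,\dots,D-1$.
Start at $p+W^{h-1}(iq,0)$ and go up to the corner of $v(F^{(i)},0)$.
Follow the walks for the children $v(F^{(i)},0),\dots,v(F^{(i)},q-1)$, each of which starts where the previous one ends.
Then go down to $p+W^{h-1}(iq+q,0)$.
The new vertical segments have total length at most $12DW^{h-1}=12W^h/q$.
The walks for the $W$ chosen children have total length at most $(1+12(h-1)/q)W^h$.
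This proves the bound on the length.

Let $g=(\omega,t,g',j_1,\dots,j_7)\in G_h$.
Some $F^{(i)}$ contains $\omega$.
By~\eqref{eq:groups}, $R(v,g)$ contains $R(v(F^{(i)},t),g'')$ for some $g''\in G_{h-1}$, and the walk for the child $v(F^{(i)},t)$ meets this set.
\end{proof}

\section{The Arborescence Lemmas}\label{sec:lemmas}

Throughout this section $\varphi$ is unsatisfiable and $T$ is an arbitrary tour.
We define the \emph{coverage} of an $h$-cell $v$ as
\[
y(v)~:=~\frac{|\{g\in G_h:~R(v,g)\cap T\ne\emptyset\}|}{|G_h|}.
\]
Note that $y(v)=0$ if $T$ does not meet $v$.
Our aim is to bound the total coverage of the $q$-cells in terms of $c(T)$.

The total coverage, suitably scaled, need not drop from one scale to the next, since a tour may use only a few pairwise disjoint sets in each cell.
In that case, however, the coverage is concentrated on few children.
To record this we add a quadratic term.
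Let
\[
\theta:=\frac{\eta}{588},\qquad \gamma:=\frac{\theta\eta}2,\qquad \psi(v):=y(v)+\theta\,y(v)^2 .
\]
The numbers $\theta$ and $\gamma$ are absolute constants, and $y(v)\le\psi(v)\le2y(v)$.
We first compare a cell with its children.

\begin{lemma}\label{lem:local}
For every $h$-cell $v$ with $h\ge1$ we have
\[
\psi(v)~\le~\frac{1+1/q}{W}\sum_{u\text{ child of }v}\bigl(\psi(u)-\gamma\,y(u)^2\bigr).
\]
\end{lemma}

\begin{proof}
Choose $g=(\omega,t,g',j_1,\dots,j_7)$ uniformly from $G_h$.
We first condition on $\omega$ and $t$.
Let $Z$ be the number of sets in the union~\eqref{eq:groups} that meet $T$, and put $y_i:=y(v(F_i,t))$.
As $f\le7$, Lemma~\ref{lem:mixing} gives
\[
\mathbb E[Z]=\sum_{i}y_i
\qquad\text{and}\qquad
\mathbb E\left[\binom Z2\right]\ge\sum_{i<i'}y_iy_{i'}-\frac3q\sum_iy_i .
\]
The number $Z-\frac27\binom Z2=Z(8-Z)/7$ is 0 for $Z=0$ and at least 1 for $1\le Z\le7$.
Therefore
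\begin{equation}\label{eq:bonferroni}
\Pr[Z\ge1\mid\omega,t]~\le~\Bigl(1+\frac1q\Bigr)\sum_iy_i-\frac27\sum_{i<i'}y_iy_{i'} .
\end{equation}

Now we condition on $t$ only and put $z_t:=\Pr[Z\ge1\mid t]$.
Let $\mu_t,Q_t,P_t$ be the quantities~\eqref{eq:moments} for the numbers $y_F:=y(v(F,t))$.
A set $F$ contains $\omega$ with probability $1/D$, and two sets $F,F'$ both contain $\omega$ with probability $|F\cap F'|/(6D)$.
Averaging~\eqref{eq:bonferroni} and the union bound over $\omega$ we get
\[
z_t~\le~\Bigl(1+\frac1q\Bigr)\mu_t-\frac27P_t
\qquad\text{and}\qquad
z_t~\le~\mu_t .
\]
By the second inequality, Lemma~\ref{lem:quadratic}, and the choice of $\theta$ and $\gamma$,
\[
\theta z_t^2~\le~\theta\mu_t^2~\le~(\theta-\gamma)\,Q_t+\frac27P_t .
\]
When we add this to the first inequality, the terms with $P_t$ cancel.
As $\theta\ge\gamma$ we obtain
\[
z_t+\theta z_t^2~\le~\Bigl(1+\frac1q\Bigr)\bigl(\mu_t+(\theta-\gamma)Q_t\bigr)
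~=~\frac{1+1/q}{D}\sum_{F\in\cF}\Bigl(\psi\bigl(v(F,t)\bigr)-\gamma\,y\bigl(v(F,t)\bigr)^2\Bigr).
\]
Finally, $y(v)$ is the average of the numbers $z_t$ over $t\in[q]$.
By convexity $\psi(v)$ is at most the average of $z_t+\theta z_t^2$, and the claim follows from $W=qD$.
\end{proof}

By Lemma~\ref{lem:grid} the coverage at any one scale is spread over a limited number of cells.
Hence the quadratic loss in Lemma~\ref{lem:local} cannot be small, and we get the main result of this section:

\begin{lemma}\label{lem:main}
For every finite set $\mathcal C$ of $q$-cells we have
\[
W^q\sum_{v\in\mathcal C}y(v)~\le~\frac{44}{\gamma q}\,\bigl(c(T)+W^q\bigr).
\]
\end{lemma}

\begin{proof}
Put $\Lambda:=4(c(T)+W^q)$.
Let $\mathcal C_h$ be the set of $h$-cells in the arborescences $A_v$ with $v\in\mathcal C$, and let
\[
\Psi_h~:=~W^h\sum_{u\in\mathcal C_h}\psi(u).
\]
By Lemma~\ref{lem:grid} at most $\Lambda/W^h$ cells in $\mathcal C_h$ have positive coverage.
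The Cauchy--Schwarz inequality implies
\[
\frac{\Psi_h^2}{4}~\le~\Bigl(W^h\sum_{u\in\mathcal C_h}y(u)\Bigr)^2~\le~\Lambda\cdot W^h\sum_{u\in\mathcal C_h}y(u)^2 .
\]
For $h<q$ each cell in $\mathcal C_h$ is a child of exactly one cell in $\mathcal C_{h+1}$.
Summing Lemma~\ref{lem:local} over $\mathcal C_{h+1}$ therefore gives
\begin{equation}\label{eq:recursion}
\Psi_{h+1}~\le~\Bigl(1+\frac1q\Bigr)\,\Psi_h\Bigl(1-\frac{\gamma\Psi_h}{4\Lambda}\Bigr).
\end{equation}
We may assume $\Psi_q>0$.
By downward induction on $h$, all factors on the right hand side of~\eqref{eq:recursion} are then positive.
Using $1/(1-x)\ge1+x$ for $0\le x<1$ we get
\[
\frac1{\Psi_{h+1}}~\ge~\Bigl(1+\frac1q\Bigr)^{-1}\Bigl(\frac1{\Psi_h}+\frac\gamma{4\Lambda}\Bigr).
\]
We apply this for $h=0,\dots,q-1$.
As $(1+1/q)^q\le e$, we obtain $1/\Psi_q\ge\gamma q/(4e\Lambda)$.
Hence
\[
W^q\sum_{v\in\mathcal C}y(v)~\le~\Psi_q~\le~\frac{4e\Lambda}{\gamma q}~\le~\frac{44}{\gamma q}\,\bigl(c(T)+W^q\bigr).\qedhere
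\]
\end{proof}

\section{Proof of the Lower Bound}\label{sec:proof}

In this section we prove Theorems~\ref{thm:reduction} and~\ref{thm:hardness}.
By Lemmas~\ref{lem:path} and~\ref{lem:main}, a unit of coverage is $\Omega(q)$ times more expensive for an unsatisfiable formula than for a satisfiable one.
We now arrange that an unsatisfiable formula also needs $\Omega(q\log m)$ times as many units.

Let $\varphi$ have $m$ clauses and let $1\le q\le m$.
We use the cells and the sets $R(v,g)$ that were defined for $\varphi$ and $q$ in Section~\ref{sec:cells}.
By adding clauses on new variables we get a second formula, with $m^q$ clauses, that is satisfiable if and only if $\varphi$ is.
Let $\kappa$, $S_0,\dots,S_{s-1}$ and $U$ be the result of applying Theorem~\ref{thm:setcover} to this second formula.
Then $|U|\ge m^q$.
Let $H\subseteq G_q^s$ be the set from Theorem~\ref{thm:hitting} for $\delta=1/(2|U|)$.

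For $i,j\in[s]$ let $v_{i,j}$ be the $q$-cell with corner $W^q\cdot(j,i)$.
Row $i$ of this array stands for the set $S_i$, and every column carries its own copy of the set cover instance.
The points of the instance $I_q$ are the corners of the leaves of the arborescences $A_{v_{i,j}}$.
For every $x\in U$, every $j\in[s]$ and every $\mathbf g=(g_0,\dots,g_{s-1})\in H$ the instance has the group
\[
R_{x,j,\mathbf g}~:=~\bigcup_{i:\;x\in S_i}R(v_{i,j},g_i).
\]
These groups are non-empty.
We put $L:=28\,\kappa sW^q$.

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then $I_q$ has a feasible tour of length at most $L$ that runs along the integer grid and contains the origin.
\end{lemma}

\begin{proof}
Choose $J\subseteq[s]$ with $|J|\le\kappa$ such that the sets $S_i$, $i\in J$, cover $U$.
For each $i\in J$ concatenate the walks from Lemma~\ref{lem:path} for $v_{i,0},\dots,v_{i,s-1}$.
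This gives a walk of length at most $13sW^q$ that starts at $(0,iW^q)$.
Join these walks by the segment from the origin to $(0,(s-1)W^q)$.
The total length is at most $14\kappa sW^q$, and traversing everything twice gives a tour of length at most $L$.

Consider a group $R_{x,j,\mathbf g}$.
There is an $i\in J$ with $x\in S_i$, and the walk for $v_{i,j}$ meets the subset $R(v_{i,j},g_i)$ of this group.
\end{proof}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable and $T$ is a feasible tour for $I_q$, then for every $j\in[s]$ we have
\[
\sum_{i\in[s]}y(v_{i,j})~\ge~\frac12\,\beta\kappa\,q\log m .
\]
\end{lemma}

\begin{proof}
Fix $j$, and let $x\in U$.
If $x\in S_i$, let $B_i$ be the set of all $g\in G_q$ with $R(v_{i,j},g)\cap T=\emptyset$.
Otherwise let $B_i:=G_q$.
If $H$ contained an element $\mathbf g$ of $B_0\times\dots\times B_{s-1}$, then $T$ would miss the group $R_{x,j,\mathbf g}$.
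So this product set has density less than $\delta$, which means
\begin{equation}\label{eq:miss}
\prod_{i:\;x\in S_i}\bigl(1-y(v_{i,j})\bigr)~<~\frac1{2|U|}.
\end{equation}

Now select each set $S_i$ independently with probability $y(v_{i,j})$.
By~\eqref{eq:miss} and the union bound over $x\in U$, the selected sets cover $U$ with probability at least $1/2$.
Whenever they do, their number is at least $\beta\kappa\log|U|\ge\beta\kappa q\log m$ by Theorem~\ref{thm:setcover}.
The sum in the lemma is the expected number of selected sets, so the claim follows.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{thm:reduction}:}
Since $q\le m$, the numbers $D$, $W$ and $\Delta$ are polynomial in $m$.
The numbers $s$ and $|U|$ are $m^{O(q)}$, and by~\eqref{eq:size} so is $|G_q|$.
By Theorem~\ref{thm:hitting} the set $H$ is computed in time $m^{O(q)}$.
The instance $I_q$ has at most $s^2(7W)^q$ points, whose coordinates are non-negative integers below $sW^q$, and it has $|U|\cdot s\cdot|H|\ge m$ groups.
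So its size and the time to compute it are $m^{O(q)}$.

The satisfiable case is Lemma~\ref{lem:yes}.
Let $\varphi$ be unsatisfiable and let $T$ be a feasible tour.
We sum Lemma~\ref{lem:no} over all $j$ and apply Lemma~\ref{lem:main} to the cells $v_{i,j}$:
\[
\frac12\,\beta\kappa sW^q\,q\log m~\le~W^q\sum_{i,j\in[s]}y(v_{i,j})~\le~\frac{44}{\gamma q}\,\bigl(c(T)+W^q\bigr).
\]
With $L=28\kappa sW^q\ge W^q$ this gives
\[
c(T)~\ge~\Bigl(\frac{\beta\gamma}{2464}\,q^2\log m-1\Bigr)L .
\]
For $\alpha:=\beta\gamma/5000$ and a sufficiently large constant $m_0$ the right hand side is at least $\alpha q^2\log m\cdot L$.
\qed
\medskip

\noindent\textit{Proof of Theorem~\ref{thm:hardness}:}
Suppose that an algorithm has approximation ratio $\rho(n)$.
By Theorem~\ref{thm:reduction}, running it on $I_q$ decides whether $\varphi$ is satisfiable, provided that
\begin{equation}\label{eq:decide}
\rho(n)~\le~\frac\alpha2\,q^2\log m .
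\end{equation}
Recall that $n\ge m$ and $\log n\le bq\log m$.
In each case we may assume that $m$ is large.

(a) Let $\rho(n)\le K\log n$ for a constant $K$.
Then~\eqref{eq:decide} holds for the constant $q:=\lceil2Kb/\alpha\rceil$, and the whole procedure takes polynomial time.

(b) Let $r:=\lceil1/\varepsilon\rceil$, $q:=\lceil(\log m)^r\rceil$ and $z:=q\log m$.
Then $\log m\le z^{1/(r+1)}$, and therefore $q^2\log m\ge z^{2-1/(r+1)}$.
On the other hand $\rho(n)=O(z^{2-\varepsilon})$.
As $1/(r+1)<\varepsilon$, inequality~\eqref{eq:decide} holds.
The whole procedure takes time quasi-polynomial in $m$.

(c) Let the algorithm need time $2^{O((\log N)^a)}$ on inputs of length $N$, where $a\ge1$.
Let $0<\delta<1$ and put $q:=\lceil m^{\delta/(2a)}\rceil$.
The function $\log^2n/\log\log n$ is increasing for large $n$, so
\[
\frac{\log^2n}{\log\log n}~\le~\frac{(bq\log m)^2}{\log(bq\log m)}~\le~\frac{(bq\log m)^2}{\log q}~\le~\frac{2ab^2}{\delta}\,q^2\log m .
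\]
Hence $\rho(n)=o(\log^2n/\log\log n)$ implies~\eqref{eq:decide}.
The whole procedure takes time $2^{O((q\log m)^a)}=2^{o(m^\delta)}$.
As $\delta$ was arbitrary, 3-SAT lies in SUBEXP, and so does every problem in NP.
\qed
\medskip

Theorem~\ref{thm:combined} follows from Proposition~\ref{prop:upper} and Theorem~\ref{thm:hardness}(c).

\section{Higher Dimensional Instances}\label{sec:higher}

Projecting a tour onto a plane does not increase its length.
So Theorem~\ref{thm:hardness} holds in $\mathbb R^d$ for every $d\ge2$.

From dimension three on it also holds for \emph{connected} neighborhoods.
Here an instance is a list of connected regions, each given as a finite union of points, segments and polygons, and $n$ is the number of regions plus the total number of their vertices.
For this problem the ratio $O(\log^{1/2}n)$ was conjectured to be intractable as well~\cite{SS,DT}.

\begin{theorem}\label{thm:connected}
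The three statements of Theorem~\ref{thm:hardness} hold for the TSP with connected neighborhoods in $\mathbb R^3$.
\end{theorem}

\begin{proof}
Put $Z:=m^3L$.
Replace every group $R$ of $I_q$ by the connected region
\[
\bigl(R\times[0,Z]\bigr)~\cup~\bigl([0,sW^q]^2\times\{Z\}\bigr),
\]
and add the origin as one more region.
The size of the instance is still $m^{O(q)}$.
If $\varphi$ is satisfiable, the tour from Lemma~\ref{lem:yes} is feasible.

Let $\varphi$ be unsatisfiable.
A feasible tour contains the origin.
If it reaches height $Z$, its length is at least $2Z\ge\alpha q^2\log m\cdot L$.
If it does not, its projection onto the first two coordinates is feasible for $I_q$, and the same bound follows from Theorem~\ref{thm:reduction}.
Now the proof of Theorem~\ref{thm:hardness} applies.
\end{proof}

In particular, unless $\mathrm P=\NP$, the logarithmic ratio of Mata and Mitchell~\cite{MM} for connected regions in the plane extends neither to disconnected regions nor to three dimensions.

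\section{Extension to \texorpdfstring{$p$}{p}-Norms and to Graphs}\label{sec:norms}

In the plane every $p$-norm is within a factor of $\sqrt2$ of the Euclidean norm, and in $\mathbb R^d$ the projection onto two coordinates does not increase any $p$-norm.
So Theorem~\ref{thm:reduction}, with a smaller constant $\alpha$, holds for all $p$-norms in all dimensions $d\ge2$.

The reduction also works for graphs.
The tour in Lemma~\ref{lem:yes} runs along the integer grid, contains the origin, and has length at most $L$.
It therefore lies in the grid graph on $\{-L,\dots,L\}^2$ with unit edge lengths.
We may assume $\kappa\le s$, so this graph has $m^{O(q)}$ vertices.
Conversely, traversing a group Steiner tree of this graph twice gives a feasible tour for $I_q$.
Thus the gap of Theorem~\ref{thm:reduction} carries over to grid graphs up to a factor of~2.
To get a directed Steiner tree instance, direct every edge both ways, take the origin as the root, and add a terminal for each group as in the proof of Proposition~\ref{prop:upper}.
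That proof also gives the matching upper bound in all of these settings.

For graphs, let $n$ be the number of vertices plus the number of groups.
Our most general result then reads as follows:

\begin{theorem}\label{thm:general}
Theorems~\ref{thm:combined} and~\ref{thm:hardness} hold for the group TSP and the group Steiner tree problem in $\mathbb R^d$ with the $p$-norm, for all fixed $d\ge2$ and $1\le p\le\infty$.
They also hold for the group Steiner tree problem in unweighted square grid graphs and in general graphs, and for the directed Steiner tree problem.
\end{theorem}

\end{document}
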